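\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemmaS}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Almost unramified maps in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Kahn and Markovic proved Ehrenpreis's conjecture that any two curves of
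genus at least two have finite \'etale coverings which are nearly
conformally equivalent \cite{KM}. The conjecture has a holomorphic
counterpart, in which one asks for a holomorphic map and allows a little
ramification instead. This makes sense in any dimension. Let $X$ and $Y$ be
projective manifolds of dimension $n$ with ample canonical class. We say that
$Y$ \emph{almost covers} $X$ if finite \'etale coverings of $Y$ map onto $X$
with ramification divisors that are arbitrarily small compared with the degree
of the map. We say that $X$ and $Y$ are \emph{almost commensurable} if they
have common coverings with arbitrarily little ramification over both. The
problem is to decide for which pairs these relations hold.

The idea of dominating an arbitrary variety by coverings of special ones,
with control of the ramification, is due to Bogomolov and Gromov; see
\cite{BH}, \cite{Gr} and, for curves, \cite{BT}. The precise definitions used
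here are ours. Our main result is that, apart from factors which are curves,
almost covering happens only for the trivial reason.

\medskip
\noindent{\bf Theorem \ref{main}.} {\sl
Let $X$ and $Y$ be projective manifolds with ample canonical class. Then $Y$
almost covers $X$ if and only if they have finite \'etale coverings of the
form
$$W\times C_1\times\dots\times C_s\longrightarrow X,\qquad
  W\times C'_1\times\dots\times C'_s\longrightarrow Y,$$
where the $C_j$ and $C'_j$ are curves and $C'_j$ almost covers $C_j$.
In particular, if no finite \'etale covering of $X$ has a curve as a direct
factor, then $Y$ almost covers $X$ if and only if $X$ and $Y$ have a common
finite \'etale covering.}
\medskip

There are two ingredients. The first is that almost commensurable manifolds
have biholomorphic universal coverings (Theorem \ref{universal}). This gives
a negative answer to both forms of the holomorphic Ehrenpreis problem in every
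dimension $n\geq2$, also for varieties over $\overline{\mathbb Q}$.

The second ingredient concerns compact quotients of the unit ball $\B^n$. For
a map $f:Y\to X$ between two of them one has
$|\deg f|\vol(X)\leq\vol(Y)$, with equality only if $f$ is homotopic to a
covering; see \cite{Co} and \cite{BCG}. We prove that for $n\geq 2$ the case
of equality is isolated, by an amount which depends on the dimension alone.
If $f$ is not homotopic to a covering, then
$$|\deg f|\vol(X)\leq(1-\eps_n)\vol(Y)$$
(Theorem \ref{gap} and Corollary \ref{degree}). This fails for $n=1$. We know
of no earlier result that gives a gap uniform in the lattice.

The work closest to the proof of the gap is that of Cao and Mok \cite{CM} and
of Koziarz and Mok \cite{KoM}. From them we take the use of the semipositive
form $\alpha=\omega-f^*\omega$ given by the Schwarz lemma, of its intersection
numbers, and of the foliation defined by its kernel. Those papers treat
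situations in which certain intersection numbers vanish exactly. The new step
here is the inequality
$\int\alpha\wedge\omega^{n-1}\leq C\int\alpha^2\wedge\omega^{n-2}$, which we
play against the Hodge index theorem.

We do not settle the problem for curves. Nor do we decide whether almost
commensurable locally symmetric manifolds are commensurable; for those we only
treat the relation of almost covering. The constant $\eps_n$ comes from a
compactness argument and is not explicit.

Section 2 contains the definitions and a comparison of volume forms. In
Section 3 we state the results and compare universal coverings. Section 4
proves the gap for ball quotients and Section 5 deduces the main theorem.
Section 4 depends on a local statement about self-maps of the ball, which is
proved by a computation in Section 6.

\subsection{Notations and conventions}\label{notation}
\begin{enumerate}
\item Projective manifolds and their finite \'etale coverings are complex and
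connected. A projective manifold is \emph{canonically polarized} if its
canonical class is ample. Two manifolds are \emph{commensurable} if they have
a common finite \'etale covering.
\item For canonically polarized $X$ we write $\omega_X$ for the unique K\"ahler
form with $\mathrm{Ric}(\omega_X)=-\omega_X$, see \cite{Au}, \cite{Ya}. It is
real analytic, it represents $2\pi c_1(K_X)$, and in local coordinates
$\omega_X=\ddb\log\omega_X^n$. By uniqueness it is compatible with products
and \'etale coverings. The universal covering of $X$ is denoted
$\widetilde X$.
\item The volume of a divisor $L$ on an $n$-fold is
$\vol(L)=\limsup n!\,h^0(mL)/m^n$. It equals $L^n$ if $L$ is nef. We put
$\vol(Z)=\vol(K_Z)$.
\item On the unit ball $\B^n\subset\C^n$ we use the form
$\omega=-(n+1)\,\ddb\log(1-|z|^2)$. A \emph{ball quotient} is a compact
manifold $Y=\Gamma\backslash\B^n$ with $\Gamma\subset\Aut(\B^n)$ discrete and
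torsion free. Then $\omega$ induces $\omega_Y$. Automorphisms of $\B^n$ are
projective linear maps.
\item\label{schwarz} For a holomorphic map $F:\B^n\to\B^n$ we put
$$\alpha_F=\omega-F^*\omega,\qquad J_F=F^*\omega^n/\omega^n .$$
If $\det F'\not\equiv0$, its divisor is denoted $R_F$. The Schwarz lemma gives
$0\leq\alpha_F\leq\omega$, and hence $J_F\leq1$. If $dF$ preserves the length
of a tangent vector $v\neq0$, then $F$ agrees with an automorphism of $\B^n$
on the complex line tangent to $v$. Indeed, we may assume that $v$ is a
Euclidean unit vector at $0$, that $F(0)=0$ and that $F'(0)v=v$. Then
$\langle F(tv),v\rangle=t$ by the Schwarz lemma in one variable, and
$|F(tv)|\leq|t|$ forces $F(tv)=tv$.
\end{enumerate}

\section{Definition of the problem}

We define the amount of ramification of a map and show that it controls the
K\"ahler--Einstein volume forms.

\subsection{The amount of ramification}\label{amount}

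Let $x:Z\to X$ be a surjective morphism of projective manifolds of dimension
$n$, with $X$ canonically polarized. Let $R_x\sim K_Z-x^*K_X$ be its
ramification divisor. We put
$$r(x)=\frac{R_x\cdot(x^*K_X)^{n-1}}{(x^*K_X)^n},\qquad
  q(x)=\frac{\deg(x)\vol(X)}{\vol(Z)}.$$
Thus $r(x)\vol(X)$ is the degree of the branch divisor $x_*R_x$, divided by
the number of sheets. We have $r(x)\geq0$ and $q(x)\leq1$. The number $r(x)$
does not change if we replace $Z$ by a finite \'etale covering, or if we lift
$x$ to a finite \'etale covering of $X$. For curves $q(x)=1/(1+r(x))$.

\begin{definition}
Two canonically polarized manifolds $X$ and $Y$ of dimension $n$ are
\emph{almost commensurable} if for every $\eps>0$ there are a projective
$n$-fold $Z$ and surjective morphisms $x:Z\to X$ and $y:Z\to Y$ with
$r(x)\leq\eps$ and $r(y)\leq\eps$. If $y$ can always be chosen \'etale, then
$Y$ \emph{almost covers} $X$.
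\end{definition}

\subsection{Volume forms}

We use two known facts about a big divisor $L$ on a projective $n$-fold $Z$.
If $N$ is nef and big, then
\begin{equation}\label{KT}
\vol(L)\,(N^n)^{n-1}\leq(L\cdot N^{n-1})^n .
\end{equation}
For nef $L$ this is the Khovanskii--Teissier inequality, and the general case
follows by Fujita approximation \cite[1.6.1, 11.4.4]{La}. If $T$ is a closed
positive current in $c_1(L)$ with absolutely continuous part $T_{ac}$, then
Boucksom's theorem \cite{Bo} gives
\begin{equation}\label{Bou}
\int_Z T_{ac}^n\leq\vol(L).
\end{equation}
Taking $L=K_Z$ and $N=x^*K_X$ in (\ref{KT}) we find
\begin{equation}\label{qr}
q(x)\geq(1+r(x))^{-n}.
\end{equation}

\begin{proposition}\label{close}
Let $x:Z\to X$ and $y:Z\to Y$ be as in the definition, with
$r(x),r(y)\leq\eps$. Put $J=x^*\omega_X^n/y^*\omega_Y^n$ and
$M=\int_Zy^*\omega_Y^n$. Then
$$\int_Z x^*\omega_X\wedge y^*\omega_Y^{n-1}\leq(1+\eps)M,\qquad
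\int_Z|J-1|\,y^*\omega_Y^n\leq3\bigl((1+\eps)^n-1\bigr)M .$$
\end{proposition}

\begin{proof}
Put $A=x^*K_X$, $B=y^*K_Y$ and $t=(1+\eps)^n$. The first inequality is
$$A\cdot B^{n-1}\leq K_Z\cdot B^{n-1}\leq(1+\eps)B^n.$$

For the second we may assume that $J$ is not identically $1$. The set
$\{J=1\}$ then has measure zero, by real analyticity. In local coordinates
let $e^{\psi_1}$ and $e^{\psi_2}$ be the densities of $x^*\omega_X^n$ and
$y^*\omega_Y^n$. The functions $\psi_i$ are plurisubharmonic weights of metrics
on $K_Z$, and so is $\psi=\max(\psi_1,\psi_2)$. The current $\ddb\psi$ equals
$x^*\omega_X$ where $\psi_1>\psi_2$, and it equals $y^*\omega_Y$ where
$\psi_2>\psi_1$. Let $\mu=y^*\omega_Y^n/M$. By (\ref{Bou}) and (\ref{qr}),
$$\int\max(J,1)\,d\mu\leq\frac{\vol(Z)}{B^n}\leq t,\qquad
\int J\,d\mu=\frac{A^n}{B^n}\geq\frac{A^n}{\vol(Z)}\geq\frac1t\geq2-t .$$
Since $|J-1|=2\max(J,1)-J-1$, the result follows.
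\end{proof}

\section{Maps with little ramification}

\subsection{The results}

\begin{theorem}\label{main}
Let $X$ and $Y$ be canonically polarized manifolds. Then $Y$ almost covers $X$
if and only if they have finite \'etale coverings of the form
$$W\times C_1\times\dots\times C_s\longrightarrow X,\qquad
  W\times C'_1\times\dots\times C'_s\longrightarrow Y,$$
where the $C_j$ and $C'_j$ are curves and $C'_j$ almost covers $C_j$.
In particular, if no finite \'etale covering of $X$ has a curve as a direct
factor, then $Y$ almost covers $X$ if and only if $X$ and $Y$ are
commensurable.
\end{theorem}

Here $s$ may be zero and $W$ may be a point. The condition is sufficient,
because for maps $f_j$ of curves the product
$f=\mathrm{id}_W\times f_1\times\dots\times f_s$ has
$r(f)=\frac1n\sum r(f_j)$. Its necessity is deduced in Section 5 from the next
two theorems.

\begin{theorem}\label{universal}
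Almost commensurable canonically polarized manifolds have holomorphically
isometric universal coverings.

More precisely, let $x_k:Z_k\to X$ and $y_k:Z_k\to Y$ be surjective morphisms
of $n$-folds with $r(x_k)\to0$ and $r(y_k)\to0$. After passing to a
subsequence, there are a coordinate ball $U\subset Y$ and holomorphic maps
$\phi_k:U\to X$ such that:
\begin{enumerate}
\item near some point of $U$ we have $\phi_k=x_k\circ s_k$, where $s_k$ is a
local section of $y_k$;
\item the $\phi_k$ converge locally uniformly to a map $\phi$ with
$\phi^*\omega_X=\omega_Y$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{gap}
For every $n\geq2$ there is an $\eps_n>0$ with the following property. Let
$Y=\Gamma\backslash\B^n$ be a ball quotient, and let $F:\B^n\to\B^n$ be a
holomorphic map which is equivariant for some homomorphism
$\Gamma\to\Aut(\B^n)$. Then either $F$ is an automorphism, or
$$\int_YF^*\omega^n\leq\int_YF^*\omega\wedge\omega^{n-1}
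\leq(1-\eps_n)\int_Y\omega^n .$$
In particular, a surjective morphism $f$ of $n$-dimensional ball quotients with
$q(f)>1-\eps_n$ is \'etale.
\end{theorem}

Each of them has a consequence of its own.

\begin{corollary}\label{discrete}
If $X$ and $Y$ are almost commensurable and $\Aut(\widetilde X)$ is discrete,
then $X$ and $Y$ are commensurable. For $n\geq2$, a smooth hypersurface
$X\subset\mathbb P^{n+1}$ of degree at least $n+3$ is almost commensurable only
to itself and its \'etale quotients.
\end{corollary}

\begin{proof}
Identify $\widetilde X$ with $\widetilde Y$ by Theorem \ref{universal}. The
group of holomorphic isometries acts properly and is discrete. Both deck groups
act cocompactly, so both have finite index in it, and so does their
intersection. The hypersurface is its own universal covering.
\end{proof}

Hence, for $n\geq2$, no countable list of varieties represents all canonically
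polarized $n$-folds up to almost commensurability, and neither do the
aspherical ones.

\begin{corollary}\label{degree}
Let $f:Y\to X$ be a continuous map of ball quotients of dimension $n\geq2$. If
$f$ is not homotopic to a covering, then
$|\deg f|\vol(X)\leq(1-\eps_n)\vol(Y)$.
\end{corollary}

\begin{proof}
We may assume that $\deg f\neq0$ and, by \cite{ES}, that $f$ is harmonic. Siu's
theorem \cite{Si} says that a harmonic map from a compact K\"ahler manifold to a
ball quotient, of real rank at least $4$ at some point, is holomorphic or
antiholomorphic. Replace $X$ by its complex conjugate if necessary and apply
Theorem \ref{gap}.
\end{proof}

\begin{remark}
Theorem \ref{gap} fails for $n=1$, since a curve of genus at least two has
coverings of arbitrarily large degree with just two simple ramification points.
For $n=2$ there are surjective morphisms of ball quotients which are not
\'etale; see \cite{To}, which extends an example of Mostow.
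\end{remark}

\subsection{Comparison of universal coverings}

We prove Theorem \ref{universal}. The branch divisor of $y_k$ may become dense
in $Y$, so we cannot expect a fixed ball over which $y_k$ is \'etale. We show
instead that some sheet continues along many lines, and then extend it by the
following standard inequality.

\begin{lemma}\label{poly}
There is a constant $c_n\geq1$ with the following property. If a homogeneous
polynomial $P$ of degree $m$ on $\C^n$ satisfies $|P|\leq1$ on a subset of the
unit sphere of normalized measure at least $1/2$, then $|P|\leq c_n^m$ on the
sphere.
\end{lemma}

\begin{proof}
We may assume that $m>0$ and $P\ne0$. The function
$u=\frac1m\log(|P|/\max|P|)$ on the sphere descends to $\mathbb P^{n-1}$. It
has maximum $0$, and $\ddb u$ is bounded below by a fixed form. The family of
all such functions is compact in $L^1$, so the mean of $|u|$ is at most a
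constant $c$. Hence $u\geq-3c$ at some point of the given subset. Take
$c_n=e^{3c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Choose $\theta>0$ such that every ball of radius $2\theta$ in $X$ lies in a
bounded coordinate chart. There is an $a>0$ such that a holomorphic map of area
at most $a$ from a disc to $X$ sends the concentric disc of half the radius into
the ball of radius $\theta$ around the image of the centre. This follows from
the mean value inequality for holomorphic curves of small area
\cite[Section 4.3]{MS}, and $a$ does not depend on the radius of the disc.

Fix a chart of $Y$ which contains the closed Euclidean ball of radius $2$. Let
$0<\delta<1/2$. For $|p|<1$ and $|v|=1$ put
$$\Delta(p,v)=\{p+tv:\ |t|<2\delta\}.$$
We omit the index $k$ for the moment, and write $d=\deg y$. Below, $C$ denotes
constants independent of $k$ and $\delta$.

By Proposition \ref{close}, the positive current $y_*x^*\omega_X$ has mass at
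most $Cd$. The divisor $y_*R_y$ has mass at most $Cr(y)d$. We average over
$(p,v)$ and use Fubini's theorem, obtaining the following estimates.
\begin{enumerate}
\item[(a)] The mean of $\int_{y^{-1}\Delta(p,v)}x^*\omega_X$ is at most
$C\delta^2d$.
\item[(b)] The mean intersection number of $\Delta(p,v)$ with $y_*R_y$ is at
most $C\delta^2r(y)d$.
\item[(c)] The mean of the integral over $|t|<2\delta$ of
$\sum_{y(z)=p+tv}|J(z)-1|$ is $o(d)$ as $k\to\infty$.
\end{enumerate}
For (c) we used the second inequality of Proposition \ref{close}.

For almost all $(p,v)$ the point $p$ is a regular value of $y$, and
$\Delta(p,v)$ meets the critical values only at general points of the branch
divisor, transversally. Then $y^{-1}\Delta(p,v)$ is a smooth branched covering
of the disc, whose total ramification is the intersection number in (b). For
$z\in y^{-1}(p)$, call $(z,v)$ \emph{free} if the germ of section through $z$
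extends to a holomorphic section $s$ over $\Delta(p,v)$.

If $(z,v)$ is not free, then the lift of some radius, starting at $z$, reaches
a ramification point. A ramification point of index $e$ is the first one reached
on such a lift for at most $e\leq2(e-1)$ points $z$. So the number of
$z\in y^{-1}(p)$ for which $(z,v)$ is not free is at most twice the total
ramification.

Now choose $(p,v)$ uniformly, and then $z\in y^{-1}(p)$ uniformly. By (b), the
probability that $(z,v)$ is free tends to $1$. By (a), the probability that it
is free and $x\circ s$ has area greater than $a$ is at most $C\delta^2/a$. Fix
$\delta$ so that this is at most $1/4$. By (c), there are numbers
$\kappa_k\to0$ such that the probability of being free and having
$$\int_{|t|<2\delta}|J(s(p+tv))-1|>\kappa_k$$
tends to $0$. It follows that for large $k$ there are a point $z_k$, at which
$y_k$ is \'etale, and a set $S_k$ of unit vectors of measure at least $1/2$, such
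that for all $v\in S_k$ the pair $(z_k,v)$ is free, the area is at most $a$, and
the last integral is at most $\kappa_k$.

Let $s_k$ be the germ of section through $z_k$ and put $p_k=y_k(z_k)$. We may
assume that $p_k$ converges to a point $p$ and that $x_k(z_k)$ converges. In a
fixed chart around the latter limit, expand the germ $\phi_k=x_k\circ s_k$ in
homogeneous polynomials:
$$\phi_k(p_k+\zeta)=\sum_{m\geq0}P_{k,m}(\zeta).$$
For $v\in S_k$ the map $t\mapsto\phi_k(p_k+tv)$ extends to $|t|<\delta$ with
values in this chart. Cauchy's inequality gives
$|P_{k,m}(v)|\leq C\delta^{-m}$ on $S_k$. By Lemma \ref{poly} we get
$|P_{k,m}|\leq C(c_n/\delta)^m$ on the whole sphere. Hence there is a
$\delta'\in(0,\delta)$, independent of $k$, such that the series converge for
$|\zeta|<\delta'$ and take their values in a fixed compact part of the chart.
By Montel's theorem a subsequence converges to a holomorphic map $\phi$. Let
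$U$ be the ball of radius $\delta'/2$ around $p$.

Put $J_\infty=\phi^*\omega_X^n/\omega_Y^n$ and
$$e(v)=\int_{|t|<\delta'/2}|J_\infty(p+tv)-1| .$$
On the lines with directions in $S_k$ the map $\phi_k$ agrees with $x_k\circ s$,
by the identity theorem. Therefore $\sup_{S_k}e\to0$, and $e$ vanishes on a set
of measure at least $1/2$. The real analytic function $J_\infty$ thus equals $1$
on a set of positive measure, hence everywhere. Applying $\ddb\log$ to
$\phi^*\omega_X^n=\omega_Y^n$ gives $\phi^*\omega_X=\omega_Y$.

Finally, an isometry between connected open subsets of complete, simply
connected, real analytic Riemannian manifolds extends to a global isometry
\cite[VI.6]{KN}. The extension of a lift of $\phi$ is holomorphic, by
analytic continuation.
\end{proof}

\section{The gap for ball quotients}

In this section we prove Theorem \ref{gap}. We write $\alpha=\alpha_F$,
$J=J_F$ and $R=R_F$. These are $\Gamma$-invariant, and we regard them also as
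objects on $Y$. Put
$$V=\int_Y\omega^n,\qquad a=\int_Y\alpha\wedge\omega^{n-1},\qquad
  b=\int_Y\alpha^2\wedge\omega^{n-2}.$$
The first inequality of the theorem follows from
$0\leq F^*\omega\leq\omega$. If $a=0$, then $F$ is a local isometry of $\B^n$
and hence an automorphism. We must therefore show that $a>0$ implies
$a\geq\eps_nV$.

If $\det F'\equiv0$, then at every point $1$ is an eigenvalue of $\alpha$ with
respect to $\omega$, and $a\geq V/n$. From now on we assume that
$\det F'\not\equiv0$. The Poincar\'e--Lelong formula reads
\begin{equation}\label{PL}
\ddb\log J=2\pi[R]-\alpha .
\end{equation}
All constants in this section depend only on $n$. Distances are taken in $\B^n$
with respect to $\omega$, and $B(p,\rho)$ denotes an open metric ball there. The
injectivity radius of $Y$ will play no role.

\subsection{The set where the Jacobian is small}

Consider the positive $\Gamma$-invariant measure
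$$\nu=\alpha\wedge(\alpha+2\pi[R])\wedge\omega^{n-2}.$$
By (\ref{PL}) we have $\nu(Y)=2b$. Lemma \ref{local} below provides a constant
$\eta\in(0,1)$ such that $J(p)\leq\eta$ implies $\nu(B(p,1))\geq\eta$. Let
$E=\{J\leq\eta\}$ and let $E_\rho$ be the open $\rho$-neighbourhood of $E$. We
write $|E_2|$ for the integral of $\omega^n$ over $\Gamma\backslash E_2$.

\begin{lemma}\label{first}
We have $|E_2|\leq C_1b$.
\end{lemma}

\begin{proof}
For $p\in E_2$ the ball $B(p,3)$ contains a ball of radius $1$ centred in $E$,
so $\nu(B(p,3))\geq\eta$. Let $v_3$ be the integral of $\omega^n$ over a ball of
radius $3$. Fubini's theorem on $\Gamma\backslash(\B^n\times\B^n)$ gives
$$\eta\,|E_2|\leq\int_Y\nu(B(p,3))\,\omega^n(p)=v_3\,\nu(Y)=2v_3b.$$
\end{proof}

\subsection{The remaining set}

\begin{lemma}\label{second}
We have $a\leq C_2|E_2|$.
\end{lemma}

\begin{proof}
Convolve the characteristic function of $E_1$ with a fixed smooth radial
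probability kernel supported in a ball of radius $1/2$. We obtain a smooth
$\Gamma$-invariant function $\chi$ with $0\leq\chi\leq1$. It equals $1$ on
$E_{1/2}$, its support lies in $E_2$, and
$$|\ddb\chi\wedge\omega^{n-1}|\leq C\omega^n,$$
with $C$ depending only on the kernel. Since $\alpha\leq\omega$,
$$\int_Y\chi\,\alpha\wedge\omega^{n-1}\leq|E_2| .$$
The function $1-\chi$ vanishes near $E$, which contains $R$. By (\ref{PL}) and
Stokes' theorem,
$$\int_Y(1-\chi)\,\alpha\wedge\omega^{n-1}
=\int_Y\log J\cdot\ddb\chi\wedge\omega^{n-1}.$$
The last integrand is supported in $E_2\setminus E$, where $\eta<J\leq1$. So the
integral is at most $C|\log\eta|\,|E_2|$. Add the two estimates.
\end{proof}

\subsection{The Hodge index theorem}

Lemmas \ref{first} and \ref{second} give $a\leq C_1C_2b$. The Hodge index
theorem on $Y$ gives $bV\leq a^2$. Hence $aV\leq C_1C_2a^2$, so that either
$a=0$ or $a\geq V/(C_1C_2)$. This proves Theorem \ref{gap} with
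$\eps_n=\min\bigl(1/n,\,1/(C_1C_2)\bigr)$.

\section{Completion of the proof}

We prove the necessity of the condition in Theorem \ref{main}. Assume that $Y$
almost covers $X$.

\subsection{Decomposition into factors}

We use the theorem of Frankel \cite{Fr}, which builds on work of Nadel
\cite{Na}. It says that a canonically polarized manifold has a finite \'etale
covering which is the product of a Hermitian locally symmetric manifold of
noncompact type and a manifold whose universal covering has discrete
automorphism group.

By \ref{amount} we may replace $X$ and $Y$ by finite \'etale coverings. So we
may assume that
$$X=X_0\times X_1\times\dots\times X_m,\qquad
  Y=Y_0\times Y_1\times\dots\times Y_l,$$
where $\Aut(\widetilde X_0)$ and $\Aut(\widetilde Y_0)$ are discrete, and where
every other factor is \emph{irreducible locally symmetric}. By this we mean that
it is the quotient of a bounded symmetric domain $D$ of positive dimension by a
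torsion free, cocompact, irreducible lattice in $\Aut(D)^\circ$.

Every finite \'etale covering of a product is dominated by a product of
coverings. We can therefore choose surjective morphisms
$$f^k:Y^k=Y^k_0\times\dots\times Y^k_l\longrightarrow X,
\qquad r(f^k)\to0,$$
with $Y^k_i\to Y_i$ finite \'etale. Let $f^k_j$ be the component of $f^k$ with
values in $X_j$.

Pass to a subsequence as in Theorem \ref{universal}. The limit $\phi$ gives a
holomorphic isometry $\widetilde Y\cong\widetilde X$, and so a bijection between
the de Rham factors of the two spaces. There are no flat factors, as the Ricci
curvature is negative. No factor of $\widetilde X_0$ or $\widetilde Y_0$ is
symmetric, as their automorphism groups are discrete. Thus $\widetilde Y_0$
corresponds to $\widetilde X_0$. By the argument of Corollary \ref{discrete},
$X_0$ and $Y_0$ are commensurable.

\subsection{Maps to an irreducible factor}

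Recall Margulis's normal subgroup theorem \cite[Chapter IV]{Ma}. In an
irreducible lattice of a connected semisimple Lie group of real rank at least
two, with trivial centre and no compact factors, every nontrivial normal
subgroup has finite index. The following consequences are standard.

\begin{lemma}\label{factor}
Let $W=\Lambda\backslash D$ be irreducible locally symmetric.
\begin{enumerate}
\item A surjective morphism from a product of projective manifolds to $W$
factors through the projection to one of the factors.
\item A surjective morphism $h:W'\to W$, with $W'$ irreducible locally
symmetric of rank at least two, is finite \'etale.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the image $\Lambda'$ of the fundamental group has finite index in
$\Lambda$, because the morphism is surjective.

A nontrivial normal subgroup of $\Lambda'$ has trivial centralizer. In rank one
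this holds since $\Lambda'$ is a torsion free non-elementary hyperbolic group.
In higher rank it follows from the normal subgroup theorem and Borel density.
In 1 the fundamental groups of the factors map to commuting normal subgroups of
$\Lambda'$, so at most one of the images is nontrivial. On each slice in the
direction of another factor, the morphism lifts to the bounded domain $D$ and is
constant.

In 2 the kernel of $\pi_1(W')\to\Lambda'$ has infinite index, so it is trivial.
The lift $h':W'\to\Lambda'\backslash D$ is therefore a homotopy equivalence. It
follows that the dimensions agree, that $h'$ has degree one, and that it
contracts no curve. A finite birational morphism to a manifold is an
isomorphism.
\end{proof}

\subsection{Matching the factors}

Let $j\geq1$, and let $D$ be a de Rham factor of $\widetilde X_j$. It corresponds
to a de Rham factor of $\widetilde Y_i$ for some $i\geq1$. The component of
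$\phi$ with values in $X_j$ is then not constant in the direction of $Y_i$. By
Theorem \ref{universal} the same holds for $f^k_j$ when $k$ is large. By Lemma
\ref{factor}, the map $f^k_j$ factors through $Y^k_i$. In particular, $i=i(j)$
does not depend on $D$.

We claim that every de Rham factor of $\widetilde Y_{i(j)}$ corresponds to one
of $\widetilde X_j$. If $Y_{i(j)}$ has rank one, there is only one factor. If it
has rank at least two, then $Y^k_{i(j)}\to X_j$ is \'etale by Lemma
\ref{factor}, and the dimensions agree. Hence $j\mapsto i(j)$ is a bijection.
After renumbering we have $l=m$ and $\dim Y_j=\dim X_j$ for all $j$, and for
$j\geq1$ we may regard $f^k_j$ as a morphism $Y^k_j\to X_j$.

Let $g^k:Y^k_0\to X_0$ be the restriction of $f_0^k$ to a slice. Its degree does
not depend on the slice, and
$\deg f^k=\deg g^k\cdot\prod_{j\geq1}\deg f^k_j$. The volume of a product is the
product of the volumes times a multinomial coefficient, which is the same for
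$X$ and for $Y^k$. Therefore
$$q(f^k)=q(g^k)\prod_{j\geq1}q(f^k_j).$$
All factors on the right are at most $1$, and $q(f^k)\to1$ by (\ref{qr}). So
$q(f^k_j)\to1$ for every $j\geq1$. There are three cases.
\begin{itemize}
\item If $Y_j$ has rank at least two, we have seen that $f_j^k$ is \'etale.
\item If $Y_j$ has rank one and dimension at least two, then $X_j$ and $Y_j$ are
ball quotients, and $f^k_j$ is \'etale for large $k$ by Theorem \ref{gap}.
\item If $Y_j$ is a curve, then $r(f_j^k)\to0$, so $Y_j$ almost covers $X_j$.
\end{itemize}
For $j=0$, and for each $j$ in the first two cases, choose a common finite
\'etale covering of $X_j$ and $Y_j$. Their product is the manifold $W$ of Theorem
\ref{main}. This completes the proof, up to Lemma \ref{local}.

\section{Computations for self-maps of the ball}

Throughout this section $n\geq2$. We write the points of $\C^n$ as $(z,w)$ with
$z\in\C^{n-1}$ and $w\in\C$, and we put $H=\B^n\cap\{w=0\}$. For a holomorphic
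map $F:\B^n\to\B^n$ we have
$$\alpha_F=(n+1)\,\ddb\varphi,\qquad
\varphi=\log\frac{1-|F|^2}{1-|z|^2-|w|^2}.$$

\begin{lemmaS}\label{normal}
Suppose that $\alpha_F$ has rank at most one everywhere, and that
$\det F'(p)=0$. After composing with automorphisms on both sides, we have $p=0$
and
$$F(z,w)=\bigl(z+w^2B(z)+O(w^3),\ w\,h(z)+O(w^2)\bigr)$$
near $0$, with $B$ and $h$ holomorphic. The form $\alpha_F$ has rank one near
$0$, its kernel along $H$ is the tangent space of $H$, and $\det F'=h$ on $H$.
\end{lemmaS}

\begin{proof}
Arrange that $p=F(p)=0$. The singular values of $F'(0)$ are $1,\dots,1,0$. After
unitary changes of coordinates, $F'(0)$ is the projection $(z,w)\mapsto(z,0)$.
By \ref{notation}(\ref{schwarz}) we have $F(z,0)=(z,0)$. Thus $\alpha_F$ vanishes
on the tangent spaces of $H$. Being semipositive, it has them in its kernel. It
is nonzero at $0$.

Write the first component of $F$ as $z+wA(z)+O(w^2)$. On $H$ we have
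$$\varphi_w=-\frac{\langle A(z),z\rangle}{1-|z|^2}.$$
The derivatives $\varphi_{w\bar z_i}$ vanish on $H$, so this is a holomorphic
function $-g(z)$. In the identity
$\sum A_i(z)\bar z_i=g(z)(1-|z|^2)$, the terms without $\bar z$ give $g=0$.
Hence $A=0$.
\end{proof}

\begin{lemmaS}\label{impossible}
In the situation of Lemma \ref{normal}, the function $h$ is not identically zero.
\end{lemmaS}

\begin{proof}
Suppose that $h=0$. Then
$$\varphi=\frac{|w|^2-2\Re\bigl(w^2\langle B(z),z\rangle\bigr)}{1-|z|^2}
+O(|w|^3),$$
with a real analytic remainder of order at least three in $w,\bar w$. At the
point $(0,w)$ this gives
\begin{align*}
\varphi_{w\bar w}&=1+O(|w|),\\
\varphi_{w\bar z_1}&=-2wB_1(0)+O(|w|^2),\\
\varphi_{z_1\bar z_1}&=|w|^2-2\Re\bigl(w^2\,\partial_1B_1(0)\bigr)+O(|w|^3).
\end{align*}
Since the rank is one, we have
$\varphi_{z_1\bar z_1}\varphi_{w\bar w}=|\varphi_{w\bar z_1}|^2$. The terms of
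order two give
$$|w|^2\bigl(1-4|B_1(0)|^2\bigr)=2\Re\bigl(w^2\,\partial_1B_1(0)\bigr).$$
Averaging over the argument of $w$, we find $|B_1(0)|=1/2$.

A unitary change of the coordinates $z$, made in both source and target,
preserves the normal form. So $|\langle B(0),e\rangle|=1/2$ for every unit vector
$e\in\C^{n-1}$. For $n\geq3$ we can take $e$ orthogonal to $B(0)$, a
contradiction.

Let $n=2$. At a point $\zeta$ near $0$, the kernel of $\alpha_F$ is spanned by
$(1,c(\zeta))$, where $c=-\varphi_{z\bar w}/\varphi_{w\bar w}$. The formulas above
show that
$$c(0)=0,\qquad \frac{\partial c}{\partial\bar w}(0)=2\overline{B(0)}\neq0 .$$
Let $F_1$ be the first coordinate of $F$. For a slope $\lambda\in\C$ put
$u(t)=F_1(\zeta+t(1,\lambda))$ and
$$S(\zeta,\lambda)=2u'(0)u'''(0)-3u''(0)^2 .$$
This is a polynomial in $\lambda$ whose coefficients are holomorphic in $\zeta$.
It vanishes whenever $u$ is fractional linear. By \ref{notation}(\ref{schwarz})
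that is the case for $\lambda=c(\zeta)$, so $S(\zeta,c(\zeta))=0$ near $0$.

Apply $\partial/\partial\bar w$ and divide by $\partial c/\partial\bar w$. We get
$(\partial_\lambda S)(\zeta,c(\zeta))=0$. By repeating this step, we see that all
derivatives of $S$ with respect to $\lambda$ vanish at $(\zeta,c(\zeta))$. Hence
$S(0,\lambda)=0$ for all $\lambda$.

On the other hand, for $\zeta=0$ we have $u(t)=t+a_2t^2+a_3t^3+\cdots$, where
$a_2=\lambda^2B(0)$ and $a_3$ has degree at most three in $\lambda$. Thus
$S(0,\lambda)=12(a_3-a_2^2)$, and its coefficient of $\lambda^4$ is
$-12B(0)^2\neq0$. This is a contradiction.
\end{proof}

\begin{lemmaS}\label{local}
There is a constant $\eta\in(0,1)$, depending only on $n$, with the following
property. If $F:\B^n\to\B^n$ is holomorphic, $\det F'\not\equiv0$ and
$J_F(p)\leq\eta$, then
$$\int_{B(p,1)}\alpha_F\wedge\bigl(\alpha_F+2\pi[R_F]\bigr)\wedge\omega^{n-2}
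\geq\eta .$$
\end{lemmaS}

\begin{proof}
Suppose not. After composing with automorphisms we obtain maps $F_k$ with
$F_k(0)=0$ and $J_{F_k}(0)\to0$, for which the integral over $B(0,1)$ tends to
zero. A subsequence converges, with all derivatives, to a holomorphic map
$F:\B^n\to\B^n$. We have $\det F'(0)=0$, and $\alpha_F^2\wedge\omega^{n-2}=0$ on
$B(0,1)$. By real analyticity the latter equation holds on $\B^n$. As $\alpha_F$
is semipositive, it has rank at most one everywhere.

If $\det F'\equiv0$, this contradicts Lemmas \ref{normal} and
\ref{impossible}.

Otherwise the currents $[R_{F_k}]$ converge to $[R_F]$. Hence
$\alpha_F\wedge[R_F]\wedge\omega^{n-2}=0$ on $B(0,1)$. This means that, at the
smooth points of the support of $R_F$ in this ball, the tangent space lies in the
kernel of $\alpha_F$. Such points exist, since $0\in R_F$. Apply Lemma
\ref{normal} at one of them. Near that point the kernel of $\alpha_F$ is a smooth
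distribution of complex hyperplanes, and both $H$ and the support of $R_F$ are
integral hypersurfaces through the point. They therefore coincide near it. So
$h=\det F'|_H$ vanishes identically, contrary to Lemma \ref{impossible}.
\end{proof}

\end{document}
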